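\documentclass[10pt]{amsart}
\usepackage{algorithm,algorithmic,amsmath,amssymb,amsfonts,hyperref}

\title[Semidefinite programming without bounds on the solution]{On the Turing model complexity of semidefinite programming without bounds on the solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sn}{\mathcal{S}^n}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lab}{\mathrm{Label}}

\newtheorem{defin}{Definition}[section]
\newtheorem{definition}[defin]{Definition}
\newtheorem{theorem}[defin]{Theorem}
\newtheorem{proposition}[defin]{Proposition}
\newtheorem{corollary}[defin]{Corollary}
\newtheorem{lemma}[defin]{Lemma}

\DeclareMathOperator{\trace}{Trace}
\DeclareMathOperator{\Diag}{Diag}

\begin{document}

\begin{abstract}
  The ellipsoid method and interior point methods solve a semidefinite
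  program in polynomial time if a ball of at most exponential radius
  contains a solution. Such a ball need not exist. We remove this
  assumption at the price of a quasi-polynomial factor. Given any
  feasible rational program with $n\times n$ matrices and $\delta>0$,
  we compute a matrix that satisfies the linear constraints exactly
  and is positive semidefinite once its diagonal is multiplied by
  $1+\delta$. The number of bit operations is $n^{O(\log n)}$ times a
  polynomial in the input size and $\log(1/\delta)$. Consequently,
  exact feasibility can be decided in quasi-polynomial time whenever
  the answer is unaffected by exponentially small relative changes of
  the data, even if all solutions are doubly exponentially large.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let $\Sn$ be the space of symmetric $n\times n$ matrices, $n\ge2$, with
inner product $\langle X,Y\rangle=\trace(XY)$. For rational
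$A_1,\ldots,A_m\in\Sn$ and $b\in\Q^m$ put
\[
\F=\{X\in\Sn : X\succeq 0,\ \langle A_j,X\rangle=b_j
\text{ for } j=1,\ldots,m\}.
\]
The claim that semidefinite programs can be solved in polynomial time
rests on the following theorem. Gr\"otschel, Lov\'asz, and Schrijver
proved it with the ellipsoid method, and de Klerk and Vallentin with an
interior point method.

\begin{theorem}[\cite{GLS,dKV}]
\label{th:known}
Suppose we are given a rational $X_0\in\F$ and rationals $r,R>0$ such
that, within the affine space defined by the equations, $\F$ contains
the ball of radius $r$ around $X_0$ and lies in the ball of radius $R$
around $X_0$. For rational $C\in\Sn$ and $\epsilon>0$ one can compute a
rational $X\in\F$ that minimizes $\langle C,X\rangle$ up to an additive
error $\epsilon$, in time polynomial in the bit size of the data,
$X_0$, $r$, $R$, and $\epsilon$.
\end{theorem}

The dependence on $\log R$ is a serious restriction. In Khachiyan's
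example
\begin{equation}
\label{eq:khachiyan}
y_0=2,\qquad
\begin{pmatrix} y_{j+1}&y_j\\ y_j&1\end{pmatrix}\succeq0
\quad (j=0,\ldots,k-1),
\end{equation}
every solution has $y_k\ge 2^{2^k}$. O'Donnell \cite{OD} found the same
growth in sum-of-squares proofs. Pataki and Touzov \cite{PT} describe
such solutions as the main obstacle to deciding feasibility in
polynomial time, and ask whether they can be represented in polynomial
space. Without a bound on the solution, the known general algorithms
take exponential time \cite{PK}. The exact problem was recently placed
in the counting hierarchy \cite{Mei}, but this does not give a
subexponential running time.

We show that the size of the solutions costs at most a quasi-polynomial
factor. Since entries of very different magnitude occur, we measure
accuracy relative to the diagonal, as is customary in the floating
point analysis of positive definite matrices \cite{DV}. Let $\Diag(X)$
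be the diagonal part of $X$, and for $\theta<1$ put
\[
\F_\theta=\{X\in\Sn : X\succeq\theta\Diag(X),\
\langle A_j,X\rangle=b_j\text{ for } j=1,\ldots,m\}.
\]
All these matrices have a nonnegative diagonal, so
$\F_\delta\subseteq\F\subseteq\F_{-\delta}$ for $0<\delta<1$. If the
diagonal is positive, the inequality says that $X$, scaled to unit
diagonal, has smallest eigenvalue at least $\theta$.

\begin{theorem}
\label{th:main}
Let $A_1,\ldots,A_m$, $b$, and $0<\delta\le 1/4$ be rational, of total
bit size $\Lambda$. A deterministic Turing machine can carry out each
of the following tasks in time $n^{O(\log n)}\Lambda^{O(1)}$.
\begin{enumerate}
\item[(i)] Find $X^*\in\F_{-\delta}$, or report correctly that
$\F=\emptyset$.
\item[(ii)] Find $X^*\in\F$, or report correctly that
$\F_\delta=\emptyset$.
\end{enumerate}
The matrix $X^*$ is returned as a quotient $Y/y$. The number $y$ and
the entries of $Y$ are sums of $O(n^2)$ terms $q2^e$, where $q\in\Q$
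and $e\in\Z$ have bit size $\Lambda^{O(1)}$.
\end{theorem}

No starting point, inner ball, or outer ball is assumed. Part (i)
produces a solution for every feasible program. Part (ii) produces an
exactly feasible solution if there is one with relative margin
$\delta$, however large its entries are. For instance,
\eqref{eq:khachiyan} has margin $1/2$: take $y_{j+1}=4y_j^2$. An
objective is handled by bisection on a constraint
$\langle C,X\rangle\le v$. Its slack is a new $1\times1$ block, which
does not affect the margin.

The theorem also decides exact feasibility for stable instances.

\begin{corollary}
\label{cor:exact}
For $t>0$ let $(P_t)$ be the feasibility problem obtained by
multiplying the diagonal entries of all $A_j$ by $t$. There is
$t^*\in[0,\infty]$ such that $(P_t)$ is feasible for $t<t^*$ and
infeasible for $t>t^*$. For rational $t\in[1/2,2]$ with
$|t-t^*|\ge 2^{-k}$, feasibility of $(P_t)$ can be decided in time
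$n^{O(\log n)}$ times a polynomial in $k$ and the input size.

In particular, this bound holds for deciding whether $\F=\emptyset$ if
the answer is unchanged when each entry of the data is perturbed by a
relative amount of at most $2^{-k}$.
\end{corollary}

These perturbations preserve zeros. This distinguishes the corollary
from bounds in terms of Renegar's normwise condition number \cite{Ren},
which is doubly exponential for \eqref{eq:khachiyan}.

The proof considers a point of the central path whose parameter is
doubly exponentially small. A short-step method would need
exponentially many iterations to get there. We show that, after a
slight rescaling of the diagonal, it suffices to know the orders of
magnitude of the $n$ diagonal entries of this point. We find these $n$
exponents by a recursive search. Each query of the search consists of
semidefinite programs to which Theorem~\ref{th:known} applies.

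Several ideas come from earlier work. Searching for a good diagonal
scaling is the principle of Chubanov's method for linear programming
\cite{Chu}. Allamigeon, Gaubert, and Skomra \cite{AGS} solve
nonarchimedean semidefinite programs with generic valuations through
stochastic games; no such genericity is needed here. Bodirsky, Loho,
and Skomra \cite{BLS} reduce stochastic games to semidefinite
feasibility. The recursion in Section~\ref{sec:search}, with two weight
vectors whose product grows, adapts the scheme of OpenAI's
quasi-polynomial algorithm for mean-payoff games \cite{OAI}; earlier
quasi-polynomial algorithms for parity games are in \cite{CJKLS,Par}.
We claim no credit for that scheme. We need it for an oracle that is
not assumed monotone, and give a complete proof.

We do not settle whether exact feasibility can be decided in polynomial
time. Section~\ref{sec:summary} describes what remains.

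\section{Preliminaries}

\subsection{Problem structure and notation}

We write $\|\cdot\|_F$ for the Frobenius norm, $\|\cdot\|_{\max}$ for
the largest absolute value of an entry, and $\pi_K$ for the orthogonal
projection onto a subspace $K$. For $t>0$ let $T_t\colon\Sn\to\Sn$
multiply the diagonal by $t$ and leave the other entries alone. This
map is self-adjoint, and $X\succeq\theta\Diag(X)$ means
$T_{1-\theta}X\succeq0$. For $z\in\Z^n$ let $D_z$ be the diagonal
matrix with entries $2^{z_i}$.

We work with the following homogeneous problem. Given a rational
subspace $L\subseteq\Sn$ and $0<\delta\le1/4$, of total size $\Lambda$,
we look for
\begin{equation}
\label{eq:goal}
X\in L\quad\text{with}\quad X\succeq0,\quad X_{11}>0.
\end{equation}
Our algorithm will return only matrices satisfying \eqref{eq:goal}, and
it will return one whenever
\begin{equation}
\label{eq:promise}
\text{there is } Z\in L\quad\text{with}\quad
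T_{1-\delta}Z\succeq0,\quad Z_{11}=1.
\end{equation}

This suffices for Theorem~\ref{th:main}. Increase $n$ by one and let
$L$ consist of the block diagonal matrices with blocks $y\in\R$ and $Y$
such that $\langle A_j,Y\rangle=b_jy$ for all $j$. This gives part (ii).
For part (i), run the algorithm on $T_{1+\delta}L$ and
$\delta/(1+\delta)$, and apply $T_{1/(1+\delta)}$ to its output.

For $J\subseteq\{1,\ldots,n\}$ let $L_J$ consist of the matrices in $L$
that vanish outside $J\times J$. We use two standard bounds.
\begin{itemize}
\item A feasible semidefinite system of order $n$ and bit size $l$ has
a solution whose norm has logarithm at most $l\,n^{O(n^2)}$ \cite{PK}.
So if \eqref{eq:promise} holds, it holds for some $Z$ with
\begin{equation}
\label{eq:radius}
\log\trace(Z)\le\Lambda^{O(1)}n^{O(n^2)}.
\end{equation}
\item There is $\kappa=2^{\Lambda^{O(1)}}\ge1$ such that for all $J$
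and $X\in L$ there is $\hat X\in L_J$ with
\begin{equation}
\label{eq:cramer}
\|X-\hat X\|_F\le\kappa\max\{|X_{kl}|:(k,l)\notin J\times J\},
\end{equation}
where an empty maximum is zero. Indeed, $X-\hat X$ only has to lie in
$L$ and agree with $X$ outside $J\times J$. This linear system is
consistent, and Cramer's rule bounds a basic solution.
\end{itemize}

\subsection{Polynomial-time operations}

Bit sizes and rational linear algebra are as in \cite{Sch}. The matrix
$D_z$ can have exponential bit size. Nevertheless, subspaces scaled by
$D_z$ can be approximated in polynomial time.

\begin{lemma}
\label{lem:scale}
Let $K\subseteq\Sn$ be a rational subspace, $z\in\Z^n$, and
$0<\eta<1$ rational. Put $K'=D_z^{-1}KD_z^{-1}$. In time polynomial in
the bit size of $K$, $z$, and $\eta$, one can compute a rational
subspace $K''$ for which there is a linear bijection
$\varphi\colon K''\to K'$ with
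\begin{equation}
\label{eq:phi}
\|\varphi(X)-X\|_F\le\eta\min\{\|X\|_{\max},\|\varphi(X)\|_{\max}\}.
\end{equation}
In particular, $\pi_{K'}-\pi_{K''}$ has operator norm at most $2\eta$.
For rational $X\in K''$, the matrix $D_z\varphi(X)D_z\in K$ can be
computed in polynomial time as a sum of at most $n^2$ terms, each a
rational matrix times a power $2^{z_k+z_l}$.
\end{lemma}

\begin{proof}
Order the positions $e=(k,l)$, $k\le l$, by increasing
$\omega_e=z_k+z_l$. Compute the reduced echelon basis $(V_e)$ of $K$
for this order. It is indexed by the pivot positions; $V_e$ has entry
$1$ at $e$, and entry $0$ at the other pivots and at all positions
before $e$. The matrices
\[
V'_e=2^{\omega_e}D_z^{-1}V_eD_z^{-1}
\]
form a basis of $K'$. Their nonzero entries are
$(V_e)_f\,2^{\omega_e-\omega_f}$ with $\omega_e\le\omega_f$. Obtain
$V''_e$ by replacing all entries of absolute value at most $\eta/n^3$
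by zero. An entry survives only if $\omega_f-\omega_e$ is polynomially
bounded, so the $V''_e$ can be computed in polynomial time.

Let $K''$ be their span and put $\varphi(V''_e)=V'_e$. The coefficients
of $X\in K''$ in this basis are its pivot entries $X_e$, which are also
the pivot entries of $\varphi(X)$. This gives \eqref{eq:phi}, and also
$D_z\varphi(X)D_z=\sum_e2^{\omega_e}X_eV_e$. Finally, both terms on the
right of
\[
\pi_{K'}-\pi_{K''}=(1-\pi_{K''})\pi_{K'}-\pi_{K''}(1-\pi_{K'})
\]
have norm at most $\eta$, by \eqref{eq:phi}.
\end{proof}

\section{The search algorithm}
\label{sec:search}

This section is purely combinatorial. We are given an arbitrary
function $\sigma\colon\Q^n\to\{\pm1\}^n$. We read $\sigma_i(z)$ as
advice to increase or decrease $z_i$. The advice is reliable only for
the coordinates whose error is nearly the largest.

\begin{definition}
\label{def:witness}
A vector $x\in\R^n$ is a \emph{lower witness} if, for all $z\in\Q^n$
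and all $M\ge0$ with $\max_j(x_j-z_j)\le M$,
\[
x_i-z_i\ge M-1\quad\Longrightarrow\quad\sigma_i(z)=+1.
\]
A vector $x'\in\R^n$ is an \emph{upper witness} if, for all $z\in\Q^n$
and all $M\ge0$ with $\max_j(z_j-x'_j)\le M$,
\[
z_i-x'_i\ge M-1\quad\Longrightarrow\quad\sigma_i(z)=-1.
\]
\end{definition}

Algorithm~\ref{alg:label} raises the tolerance from $1$ to a power of
two $\tau$. It uses two positive weight vectors $\mu,\nu\in\Q^n$. We
write $\mu(\Omega)=\sum_{i\in\Omega}\mu_i$.

\begin{algorithm}
\caption{$\Lab(z,\tau,\mu,\nu)$}
\label{alg:label}
\begin{algorithmic}
\STATE If $\tau\le1$, return $\sigma(z)$.
\STATE If $\mu_i\nu_i>1$ for all $i$, return $+1$ where $\mu_i\le1$ and
$-1$ elsewhere.
\STATE Set $s=\tau/512$ and $p=z$.
\STATE \textbf{First pass.} Repeat $9\cdot512$ times: add $s$ to those
$p_i$ for which $\Lab(p,s,\frac43\mu,\nu)$ returns $+1$. Then set
$u=p-z$.
\STATE \textbf{Second pass.} Repeat $18\cdot512$ times: subtract $s$
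from those $p_i$ for which $\Lab(p,s,\mu,\frac43\nu)$ returns $-1$.
Then set $d=z+u-p$.
\STATE \textbf{Guess.} Set $g=\Lab(p,\tau/2,\mu,\nu)$.
\STATE Reset $g_i=+1$ if $u_i>4\tau$ and $d_i\le13\tau$.
\STATE Reset $g_i=-1$ if $u_i\le4\tau$ and $d_i>13\tau$.
\STATE Set $(\mu'_i,\nu'_i)=(\frac23\mu_i,2\nu_i)$ if $g_i=+1$, and
$(\mu'_i,\nu'_i)=(2\mu_i,\frac23\nu_i)$ otherwise.
\STATE \textbf{Third pass.} Set $p=z$. Repeat $3\cdot512$ times:
$p\leftarrow p+\frac s2\Lab(p,s,\mu',\nu')$.
\STATE Return $+1$ where $p_i>z_i$ and $-1$ elsewhere.
\end{algorithmic}
\end{algorithm}

\begin{lemma}
\label{lem:label}
Let $x$ be a lower witness, put $h=x-z$, and let $M\ge128\tau$ satisfy
\[
\max_jh_j\le M\qquad\text{and}\qquad
\mu(\{j:h_j\ge M-128\tau\})\le1.
\]
Then $\Lab(z,\tau,\mu,\nu)$ returns $+1$ at every $i$ with
$h_i\ge M-\tau$. The same holds for an upper witness $x'$, with
$h=z-x'$, with $\nu$ in place of $\mu$, and with $-1$ in place of $+1$.
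\end{lemma}

\begin{proof}
For $\tau\le1$ this follows from Definition~\ref{def:witness}. Next
suppose that $\mu_i\nu_i>1$ for all $i$. An index that must receive
$+1$ has $\mu_i\le1$. An index that must receive $-1$ has $\nu_i\le1$,
hence $\mu_i>1$. So the second line of the algorithm is correct.

For the remaining case we use induction on $\tau$. We may assume that
$\max_jh_j\ge M-\tau$. Put
\[
\Omega=\{j:h_j\ge M-128\tau\},\qquad
\Omega_0=\{j:h_j\ge M-4\tau\}.
\]
At a point $p$, the \emph{height} of $i$ is $x_i-p_i$ for a lower
witness and $p_i-x'_i$ for an upper witness. The \emph{gap} of $i$ is
the maximum height minus the height of $i$.

Until the third pass we have $\|p-z\|_\infty\le18\tau$. Thus the
maximum height is at least $M-19\tau\ge64\tau$. An index with gap at
most $64\tau$ has $h_i\ge M-101\tau$, so it lies in $\Omega$. Therefore
the induction hypothesis applies, with the maximum height in the role
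of $M$, to each of these calls in which the weights belonging to our
witness are unchanged.

\smallskip
\emph{Step 1: for a lower witness,
$\mu(\{i\in\Omega_0:g_i=-1\})\le1/4$.}
Call a round of the first pass \emph{light} if the indices with gap at
most $128s$ have $\mu$-weight at most $3/4$. In a light round the
induction hypothesis applies, so all indices with gap at most $s$
receive $+1$. The maximum height then drops by exactly $s$, and no gap
increases. In any other round the gaps increase by at most $s$. Hence,
from the first round that is not light onwards, every round of this
pass ends with
\begin{equation}
\label{eq:flat}
\mu(\{i:\text{the gap of $i$ is at most }129s\})>3/4.
\end{equation}
If all rounds are light, the maximum height ends at most $M-9\tau$, and
so $u_i\ge5\tau$ for all $i\in\Omega_0$.

In the second pass the induction hypothesis always applies. Only
indices with gap greater than $s$ are moved, and their gaps decrease by
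$s$. The other gaps do not change, so \eqref{eq:flat} is preserved. An
index $i\in\Omega_0$ enters this pass with gap at most $4\tau+9\tau$.
Hence $d_i\le13\tau$, and $g_i$ is not reset to $-1$.

If all rounds were light, then $g_i$ is reset to $+1$ on all of
$\Omega_0$. Otherwise \eqref{eq:flat} holds when the guess is made.
Since $129s\le\tau/2$, that call returns $+1$ on a subset of $\Omega$
of weight greater than $3/4$. As $\mu(\Omega)\le1$, the claim follows.

\smallskip
\emph{Step 2: for an upper witness,
$\nu(\{i\in\Omega_0:g_i=+1\})\le1/4$.}
The two passes exchange roles. In the first pass the induction
hypothesis always applies, the maximum height does not change, and the
gap of $i$ decreases by $u_i$. For $i\in\Omega_0$ this gives
$u_i\le4\tau$, so $g_i$ is not reset to $+1$. In the second pass,
define light rounds using $\nu$. If all rounds are light, the maximum
height ends at most $M-18\tau$. Then $d_i\ge14\tau$ on $\Omega_0$, and
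$g_i$ is reset to $-1$ there. Otherwise \eqref{eq:flat} holds for $\nu$
at the end of the pass, and we conclude as in Step~1.

\smallskip
\emph{Step 3: the third pass.}
This step is symmetric, so consider a lower witness. By Step~1,
\[
\mu'(\Omega_0)\le\tfrac23+\tfrac43\cdot\tfrac14=1.
\]
We show that after $k$ rounds all heights are at most $M_k=M-ks/2$.
Suppose this holds for some $k<3\cdot512$. An index of height at least
$M_k-128s$ has $h_i\ge M-ks-128s\ge M-4\tau$, so it lies in $\Omega_0$.
Also $M_k\ge128s$. By the induction hypothesis, heights of at least
$M_k-s$ drop by $s/2$ in the next round. The other heights rise by at
most $s/2$. This proves the bound for $k+1$.

At the end all heights are at most $M-3\tau/2$. So $h_i\ge M-\tau$
implies $p_i>z_i$.
\end{proof}

\begin{proposition}
\label{prop:search}
Given an integer $W\ge4$, one can compute $z\in\Z^n$ such that
\[
x_i-129\le z_i\le x'_i+129\qquad(i=1,\ldots,n)
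\]
for all lower witnesses $x$ with $\max_jx_j\le W$ and all upper
witnesses $x'$ with $\min_jx'_j\ge-W$. This takes
$(\log_2W)^{O(\log n)}$ bit operations and evaluations of $\sigma$, at
points whose coordinates have $O(\log W)$ bits.
\end{proposition}

\begin{proof}
Start with $z=0$ and $M=W$, and let $\mu_i=\nu_i=1/n$. While $M\ge128$,
let $\tau$ be the largest power of two not exceeding $M/128$, and set
\[
z\leftarrow z+\tfrac\tau2\Lab(z,\tau,\mu,\nu),\qquad
M\leftarrow M-\tfrac\tau2.
\]
By Lemma~\ref{lem:label}, the inequalities $x_i-M\le z_i\le x'_i+M$ are
preserved, just as in Step~3. After $O(\log W)$ rounds we have $M<128$,
and we round $z$ down.

A call of Algorithm~\ref{alg:label} that does not return at once makes
one recursive call with the same weights. It makes $a=30\cdot512$
further calls, in each of which every product $\mu_i\nu_i$ is
multiplied by $4/3$. All these calls at least halve $\tau$. Suppose
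that $\tau\le2^k$, and that $l$ such multiplications make all products
exceed $1$. Then the recursion tree has at most $(1+ak)^l$ leaves. This
follows by induction from
\[
(1+a(k-1))^l+a(1+a(k-1))^{l-1}\le(1+ak)^l.
\]
Here $k\le\log_2W$ and $l=O(\log n)$. All coordinates that occur are
multiples of $2^{-9}$ of absolute value $O(W)$, and the weights have
$O(\log n)$ bits.
\end{proof}

\section{Witnesses from the central path}
\label{sec:path}

We return to the subspace $L$. For a positive integer $w_0$ define
\[
W=3^nw_0,\quad \varepsilon=4^{-W},\quad
\gamma=\frac{\delta}{8N},\quad \rho=4^{-c},\quad B=n(c+131),
\]
where $N$ is the least power of two with $N\ge n(W+1)$, and $c$ is the
least integer with $\rho\le\gamma/(2^{13}n^3)$. We require that
\begin{equation}
\label{eq:w0}
4^{w_0}\ge\trace(Z),\qquad 2^{w_0}\ge8\kappa n/\delta,\qquad w_0\ge8B,
\end{equation}
for every $Z$ satisfying \eqref{eq:radius}. Since
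$B=O(n^2+n\log(w_0/\delta))$, all three conditions hold for
$w_0=(2^{n^3}\Lambda)^{C_0}$ with a large absolute integer constant
$C_0$. We fix this choice. Then
\begin{equation}
\label{eq:logW}
\log W=O(n^3+\log\Lambda),
\end{equation}
and $c$, $B$, and the bit size of $\gamma$ are polynomial in $\Lambda$.
The number $\varepsilon$ occurs only in the analysis.

For $t\in[1/2,1]$ define
\[
\Phi(t)=\fr{1}{\ln4}\max\{\ln\det(T_tY)-\trace(Y):
Y\in\varepsilon I+L,\ T_tY\succ0\}.
\]
The matrix $\varepsilon I$ is feasible, and the objective is strictly
concave with compact superlevel sets. Let $Y(t)$ be the unique
maximizer and put $S(t)=(T_tY(t))^{-1}$. The optimality condition is
\begin{equation}
\label{eq:opt}
T_tS(t)\in I+L^\perp.
\end{equation}
Thus $(T_tY(t),\varepsilon S(t))$ is the point with parameter
$\varepsilon$ on the infeasible-start central path of the subspaces
$L_t=T_tL$ and $L_t^\perp=T_{1/t}L^\perp$.

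Expanding $\langle T_tS(t)-I,\,Y(t)-\varepsilon I\rangle=0$ gives
\begin{equation}
\label{eq:trace}
\trace(Y(t))+\varepsilon t\trace(S(t))=n(1+\varepsilon)\le2n.
\end{equation}
Increasing $t$ adds a positive diagonal matrix to $T_tY$, so $\Phi$ is
increasing. Taking $Y=\varepsilon I$, and using
$\ln\det X\le\trace(X)$, we also get
\begin{equation}
\label{eq:range}
-N\le\Phi(t)\le0.
\end{equation}

Now fix a rational $t\in[1-\delta,1-\delta/2]$ and put
\[
P=T_tY(t-\gamma),\qquad Q=T_{(t+\gamma)/t}\,S(t+\gamma),
\]
\[
x_i=\log_4P_{ii},\qquad x'_i=-\log_4Q_{ii}.
\]
Shifting the parameter by $\gamma$ gives both matrices a margin.

\begin{lemma}
\label{lem:PQ}
The following statements hold.
\begin{enumerate}
\item[(a)] $P\in t\varepsilon I+L_t$ and $Q\in t^{-1}I+L_t^\perp$.
\item[(b)] $P\succeq\gamma\Diag(P)$ and $Q\succeq\gamma\Diag(Q)$.
\item[(c)] All $x_i$ and $x'_i$ lie in $[-W-c+1,\,c-1]$.
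\item[(d)] $\sum_ix_i\ge\Phi(t-\gamma)$ and
$\sum_ix'_i\le\Phi(t+\gamma)+2n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the definition of $Y$ and from \eqref{eq:opt}.
Part (b) follows from $t+\gamma\le1$ and the identities
\begin{equation}
\label{eq:split}
P=T_{t-\gamma}Y(t-\gamma)+\frac\gamma t\Diag(P),\qquad
Q=S(t+\gamma)+\frac{\gamma}{t+\gamma}\Diag(Q).
\end{equation}
Every $X\succ0$ satisfies $X_{ii}(X^{-1})_{ii}\ge1$. Together with
\eqref{eq:trace}, this shows that $P_{ii}$ and $1/Q_{ii}$ lie in
$[\varepsilon/(4n),2n]$. This gives (c), because $4n\le4^{c-1}$.
Finally, by Hadamard's inequality, \eqref{eq:split}, and
\eqref{eq:trace},
\begin{align*}
\sum_ix_i&\ge\log_4\det(T_{t-\gamma}Y(t-\gamma))\ge\Phi(t-\gamma),\\
\sum_ix'_i&\le-\log_4\det S(t+\gamma)\le\Phi(t+\gamma)+2n.\qedhere
\end{align*}
\end{proof}

We next define a function $\sigma$, depending on $t$, that can be
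evaluated without knowing $P$ or $Q$. Given $z\in\Q^n$, obtain
$\bar z\in\Z^n$ by rounding each coordinate down and then moving it to
the nearest point of $[-W,0]$. Put $D=D_{\bar z}$ and
$K'=D^{-1}L_tD^{-1}$, so that $K'^\perp=DL_t^\perp D$. By
Lemma~\ref{lem:scale} we can compute a rational orthogonal projection
$\Pi$ within distance $\rho$ of $\pi_{K'^\perp}$ in operator norm.

Set $\sigma_i(z)=+1$ if $z_i<-W$, and $\sigma_i(z)=-1$ if $z_i>0$.
Otherwise compute
\begin{equation}
\label{eq:test}
v_i=\max\{X_{ii}: X\succeq0,\ X_{jj}\le1\text{ for all }j,\
\|\Pi X\|_{\max}\le2n\rho\}
\end{equation}
with error at most $1/64$. Set $\sigma_i(z)=+1$ if the computed value
exceeds $1/32$, and $\sigma_i(z)=-1$ if it does not.

Theorem~\ref{th:known} applies to \eqref{eq:test} after the slacks are
added as $1\times1$ blocks. Indeed, at $X=\rho I$ all slacks are at
least $\rho$, so we may take $r=\rho$ and $R=O(n)$. Hence $\sigma(z)$
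is computed in time polynomial in $\Lambda$ and the bit size of $t$ and
$z$.

\begin{lemma}
\label{lem:oracle}
The vector $(x_i-c)_i$ is a lower witness for $\sigma$, and
$(x'_i+c)_i$ is an upper witness.
\end{lemma}

\begin{proof}
Let $M\ge c$, $\max_j(x_j-z_j)\le M$, and $x_i-z_i\ge M-1$. We must
show that $\sigma_i(z)=+1$. Lemma~\ref{lem:PQ}(c) gives $z_i\le0$, so
we may assume $-W\le z_i\le0$. Then $x_i-\bar z_i\ge M-1$. Moreover
$x_j-\bar z_j\le M+1$ for all $j$; for $z_j>0$ this uses $x_j\le c$.
Therefore
\[
X=4^{-M-1}D^{-1}PD^{-1}\succeq0
\]
has $X_{jj}\le1$ for all $j$, and $X_{ii}\ge1/16$. In particular
$\|X\|_F\le n$. By Lemma~\ref{lem:PQ}(a) and
$\varepsilon D^{-2}\preceq I$, its distance from $K'$ is at most
$\sqrt n\rho$. Hence $\|\Pi X\|_F\le2n\rho$. So $v_i\ge1/16$ and
$\sigma_i(z)=+1$.

Now let $M\ge c$, $\max_j(z_j-x'_j)\le M$, and $z_i-x'_i\ge M-1$.
Lemma~\ref{lem:PQ}(c) gives $z_i\ge-W$, so we may again assume
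$-W\le z_i\le0$. Then $\bar z_i-x'_i\ge M-2$. Moreover
$\bar z_j-x'_j\le M$ for all $j$; for $z_j<-W$ this uses
$x'_j\ge-W-c$. Therefore
\[
\tilde Q=4^{-M}DQD\succeq\gamma\Diag(\tilde Q)
\]
has $\tilde Q_{ii}\ge1/16$ and $\|\tilde Q\|_F\le n$. By
Lemma~\ref{lem:PQ}(a) and $D\preceq I$, we have
$\|\pi_{K'}\tilde Q\|_F\le2\sqrt n\rho$. Every feasible $X$ in
\eqref{eq:test} satisfies $\|X\|_F\le n$ and
$\|\pi_{K'^\perp}X\|_F\le3n^2\rho$. Splitting the inner product along
$K'$ and $K'^\perp$ gives
\[
\frac\gamma{16}X_{ii}\le\langle\tilde Q,X\rangle
\le2\sqrt n\rho\cdot n+n\cdot3n^2\rho\le5n^3\rho.
\]
So $v_i<1/64$ and $\sigma_i(z)=-1$.
\end{proof}

\section{Choosing the perturbation}
\label{sec:choose}

Let $z(t)$ be the output of Proposition~\ref{prop:search} for this
function $\sigma$, and put $G(t)=\sum_iz_i(t)$. By
Lemmas~\ref{lem:PQ}(c) and~\ref{lem:oracle},
\begin{equation}
\label{eq:between}
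x_i-c-129\le z_i(t)\le x'_i+c+129.
\end{equation}
Summing and using Lemma~\ref{lem:PQ}(d), we obtain
\begin{equation}
\label{eq:sandwich}
\Phi(t-\gamma)-B\le G(t)\le\Phi(t+\gamma)+B.
\end{equation}
The two sides of \eqref{eq:between} can be far apart, but only where
$\Phi$ increases steeply. We avoid such $t$ by bisection.

\begin{lemma}
\label{lem:bisect}
With $O(\log N)$ evaluations of $z(\cdot)$ one can find
$t\in[1-\delta+2\gamma,\,1-\delta/2]$ such that
\begin{equation}
\label{eq:close}
|z_i(t)-x_i|\le7B\qquad(i=1,\ldots,n),
\end{equation}
where $x$ is the vector belonging to this $t$.
\end{lemma}

\begin{proof}
By \eqref{eq:range} and \eqref{eq:sandwich}, the increment of $G$ over
$[1-\delta,1-\delta/2]$ is at most $N+2B$. Halve this interval
$\log_2N$ times, always keeping a half with the smaller increment. The
final interval has length $4\gamma$. Its midpoint $t$ satisfies
\[
G(t+2\gamma)-G(t-2\gamma)\le(N+2B)/N\le3B.
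\]
Applying \eqref{eq:sandwich} at the two endpoints gives
$\Phi(t+\gamma)-\Phi(t-\gamma)\le5B$. Applying it at $t$, together with
Lemma~\ref{lem:PQ}(d), gives $\sum_i(z_i(t)-x_i)\le6B$. By
\eqref{eq:between} each term of this sum is at least $-B/n$. This
proves \eqref{eq:close}.
\end{proof}

\section{Rounding to an exact solution}
\label{sec:round}

Fix $t$ and $z=z(t)$ from Lemma~\ref{lem:bisect}. For
$j=0,\ldots,n-1$ put
\[
w_j=3^jw_0,\qquad J_j=\{i:z_i>-2w_j\},
\]
and let $\beta=\delta\,4^{-14B}/(16n)$. The bit size of $\beta$ is
polynomial in $\Lambda$. We write $X_J$ for the principal submatrix of
$X$ indexed by $J$.

\begin{lemma}
\label{lem:face}
Suppose that \eqref{eq:promise} holds. Then one of the sets $J=J_j$
contains $1$ and admits a matrix
\[
X'\in D_z^{-1}L_JD_z^{-1}\quad\text{with}\quad
\beta I\preceq X'_J\preceq I.
\]
\end{lemma}

\begin{proof}
Put $t'=t-\gamma\in[1-\delta,1-\delta/2]$, $Y=Y(t')$, and $S=S(t')$.
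Since $T_{t'}Y\succ0$, we have
\begin{equation}
\label{eq:Ymargin}
\tfrac\delta2\Diag(Y)\preceq Y\preceq n\Diag(Y).
\end{equation}
Take $Z$ satisfying \eqref{eq:promise} and \eqref{eq:radius}. Then
$T_{t'}Z\succeq0$, and $\langle S,T_{t'}Z\rangle=\trace(Z)$ by
\eqref{eq:opt}. Hence
\[
T_{t'}Z\preceq\trace(Z)\,S^{-1}=\trace(Z)\,T_{t'}Y,
\]
and so $Y_{11}\ge4^{-w_0}$ by \eqref{eq:w0}.

The $n$ intervals $[4^{-3w_j},4^{-w_j})$ are disjoint, and none of them
contains $Y_{11}$. So one of them contains no diagonal entry of $Y$.
For this $j$ put $w=w_j$ and $J=\{i:Y_{ii}\ge4^{-w}\}$. Then $1\in J$.
Recall that $x_i=\log_4(tY_{ii})$ and $w\ge8B$. By \eqref{eq:close},
\[
z_i\ge-w-\tfrac12-7B>-2w\quad(i\in J),\qquad
z_i<-3w+7B<-2w\quad(i\notin J).
\]
Thus $J=J_j$.

We have $Y\succeq0$, $\trace(Y)\le2n$, and $\varepsilon\le4^{-3w}$.
Therefore the entries of $Y-\varepsilon I\in L$ outside $J\times J$
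have absolute value at most $n4^{-3w/2}$. By \eqref{eq:cramer} and
\eqref{eq:w0} there is $\hat Y\in L_J$ with
\[
\|\hat Y-Y\|_F\le2\kappa n\,4^{-3w/2}\le\tfrac\delta4\,4^{-w}.
\]
With \eqref{eq:Ymargin} this gives
\[
\tfrac\delta4\Diag(Y_J)\preceq\hat Y_J\preceq2n\Diag(Y_J).
\]
By \eqref{eq:close}, $4^{-7B}\le4^{-z_i}Y_{ii}\le2\cdot4^{7B}$. Hence
$X'=D_z^{-1}\hat YD_z^{-1}/(4n\,4^{7B})$ has the required properties.
\end{proof}

For each $J=J_j$ that contains $1$, apply Lemma~\ref{lem:scale} with
$K=L_J$ and $\eta=\beta/8$. Then solve
\begin{equation}
\label{eq:final}
\max\{\lambda: X\in K'',\ \lambda I\preceq X_J\preceq2I,\
\lambda\ge-2\}
\end{equation}
with error at most $\beta/4$. To apply Theorem~\ref{th:known}, take as
variable the block diagonal matrix with blocks $X_J-\lambda I$,
$2I-X_J$, and $\lambda+2$. The starting point $X=0$, $\lambda=-1$
admits $r=1$ and $R=O(n)$.

\begin{lemma}
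\label{lem:final}
If the computed solution of \eqref{eq:final} has $\lambda\ge\beta/2$,
then $D_z\varphi(X)D_z$ satisfies \eqref{eq:goal}. If
\eqref{eq:promise} holds, this happens for at least one $J$.
\end{lemma}

\begin{proof}
If $\lambda\ge\beta/2$, then $\|X\|_{\max}\le2$, and \eqref{eq:phi}
gives $\varphi(X)_J\succeq\frac\beta4I$. So $D_z\varphi(X)D_z$ lies in
$L_J$ and is positive definite on $J$, which contains $1$.

Under \eqref{eq:promise}, take $J$ and $X'$ from Lemma~\ref{lem:face}.
By \eqref{eq:phi}, the matrix $\varphi^{-1}(X')$ is feasible in
\eqref{eq:final} with $\lambda=7\beta/8$. The computed value is then at
least $5\beta/8$.
\end{proof}

\section{Summary and conclusion}
\label{sec:summary}

Algorithm~\ref{alg:main} collects the steps.

\begin{algorithm}
\caption{Semidefinite feasibility without bounds on the solution}
\label{alg:main}
\begin{algorithmic}
\REQUIRE a rational subspace $L\subseteq\Sn$ and a rational
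$0<\delta\le1/4$.
\STATE Compute $w_0$, $W$, $N$, $\gamma$, $\rho$, $B$, and $\beta$.
\STATE Find $t$ and $z=z(t)$ by the bisection of
Lemma~\ref{lem:bisect}.
\FOR{each $j\in\{0,\ldots,n-1\}$ with $1\in J_j$}
\STATE Solve \eqref{eq:final} for $J=J_j$. If $\lambda\ge\beta/2$,
return $D_z\varphi(X)D_z$.
\ENDFOR
\STATE Report that \eqref{eq:promise} is false.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem \ref{th:main}]
Algorithm~\ref{alg:main} is correct by Lemma~\ref{lem:final}, and its
output has the stated form by Lemma~\ref{lem:scale}. All numbers that
it handles have polynomial bit size. By Proposition~\ref{prop:search},
Lemma~\ref{lem:bisect}, and \eqref{eq:logW}, the running time is
\[
(n^3+\log\Lambda)^{O(\log n)}\Lambda^{O(1)}.
\]
If $\log\Lambda\le n^3$, the first factor is $n^{O(\log n)}$. Otherwise
it is at most $(\log\Lambda)^{O(\log\log\Lambda)}=O(\Lambda)$.
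\end{proof}

The triple $(z,J,X)$ from the last step is a certificate of feasibility
that can be checked in polynomial time. This answers the representation
question of \cite{PT} for all programs with margin $2^{-k}$, where $k$
is polynomial in the input size.

\begin{proof}[Proof of Corollary \ref{cor:exact}]
Problem $(P_t)$ is feasible exactly when $\F_{1-1/t}\ne\emptyset$.
These sets decrease as $t$ grows, which gives $t^*$. Similarly, the set
$\F_\theta$ formed with the data of $(P_t)$ is nonempty exactly when
$(P_{t/(1-\theta)})$ is feasible. Run part (ii) of
Theorem~\ref{th:main} on $(P_t)$ with $\delta=2^{-k-3}$. If $t<t^*$,
then $t/(1-\delta)<t^*$, and a solution is found. If $t>t^*$, there is
none. For the last assertion take $t=1$; the hypothesis implies
$|1-t^*|\ge2^{-k}$.
\end{proof}

Replacing $n^{O(\log n)}$ by a polynomial is at least as hard as
solving Condon's simple stochastic games \cite{Con} in polynomial time.
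The following proof is a variant of the reduction in \cite{BLS} that
tolerates the relative error.

\begin{proposition}
Deciding whether a vertex of a stopping simple stochastic game has
value at least $1/2$ reduces in polynomial time to task \textup{(i)} of
Theorem~\ref{th:main}.
\end{proposition}

\begin{proof}
Let the game have $k$ vertices, where each nonterminal vertex has two
successors. Let $v_i$ be the value of vertex $i$, and let $i_0$ be the
given vertex. The values have denominators at most $4^k$ \cite{Con}.
Under positional strategies, the expected length of a play is at most
$k2^k$. Put $q=4k+2$ and $\delta=4^{-k}/10$.

Introduce a variable $y_i\ge0$ for each vertex. If $i$ has successors
$j,l$, impose $y_i\le y_j+y_l$ at a vertex of Max,
$y_i\le\min\{y_j,y_l\}$ at a vertex of Min, and $y_i^2\le y_jy_l$ at a
random vertex. Add $y_{\mathrm{lose}}\le1$ and, for $0\le j<q$,
\[
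a_0=2,\quad a_j^2\le a_{j+1},\quad a_q\le y_{i_0},\qquad
d_0=y_{\mathrm{win}}/4,\quad d_j^2\le d_{j+1}y_{\mathrm{win}},\quad
d_q\le1.
\]
Each inequality is a semidefinite block of order one or two. If
$v_{i_0}\ge1/2$, then $y_i=4^{2^qv_i}$ extends to a point of $\F$.

Conversely, consider a point of $\F_{-\delta}$. It satisfies the linear
constraints exactly and the quadratic ones up to a factor
$(1+\delta)^2$. Hence $\log_2y_{i_0}\ge2^q(1-3\delta)$ and
$\log_2y_{\mathrm{win}}\le2^q(2+3\delta)$. Let Max always move to a
successor with the larger $y$, and let Min play optimally. Then
$\log_2y$ drops by at most $1$ per move in expectation, and so
\[
2^q(1-3\delta)\le k2^k+v_{i_0}2^q(2+3\delta).
\]
This fails if $v_{i_0}\le(1-4^{-k})/2$. Thus $v_{i_0}\ge1/2$.
\end{proof}

The exact problem remains open for programs whose threshold $t^*$
equals $1$ or is extremely close to it. There the answer depends on
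cancellation between entries, as in the reduction from arithmetic
circuit evaluation by Tarasov and Vyalyi \cite{TV}. The margin also
depends on the basis. It would be interesting to know whether
Theorem~\ref{th:main}(ii) extends to programs that have a margin only
after an unknown rational congruence of polynomial bit size.

\end{document}
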